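\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bL}{\mathbf L}
\newcommand{\eps}{\varepsilon}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\jz}{\langle z\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{oss}[teo]{Remark}

\title[Curvature bounds from area in every codimension]{A weak $L^1$ curvature bound for minimal submanifolds of every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the area of a minimal submanifold of $\R^N$, of any dimension and codimension, controls its second fundamental form in weak $L^1$. The exponent is optimal. The estimate holds for all stationary integral varifolds, together with a bound for the curvature carried by their edges.
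\end{abstract}

\maketitle

\section{Introduction}

Let $2\le n<N$ and let $\bB_r(x)$ be the open ball in $\R^N$, with the center omitted when it is $0$. We identify an $n$-plane $S$ with the orthogonal projection onto it, and write $\dv_SX=S:DX$ and $\Delta_S\chi=S:D^2\chi$. An $n$-varifold $V$, with weight measure $\mu$, is \emph{stationary} in an open set $O$ if
$$\int \dv_SX(x)\,dV(x,S)=0\qquad\text{for every}\quad X\in C^1_c(O;\R^N).$$
Properly immersed minimal submanifolds, and their limits under an area bound, are stationary integral varifolds. We refer to \cite{All72,Sim} for the basic theory.

By a theorem of Menne \cite{Men}, a stationary integral varifold is covered, up to a $\mu$-null set, by countably many $C^2$ submanifolds whose mean curvature vanishes $\mu$-almost everywhere. Their second fundamental forms define the \emph{second fundamental form} $A_V$ at $\mu$-almost every point.

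Curvature can also sit on the singular set. Let $\mathcal S_V$ be the set of points of $\spt\mu$ at which no tangent cone is supported in an $n$-plane. An \emph{open book} is a cone $C=\sum_i\theta_iH_i$ made of $n$-dimensional half-planes with a common boundary. If $\alpha_{ij}\in[0,\pi]$ is the angle between $H_i$ and $H_j$, we set
$$b(C):=\sum_{i,j}\theta_i\theta_j\,(\pi-\alpha_{ij})\sin\alpha_{ij}.$$
For two planes crossing at a small angle, $b$ is comparable to that angle. We denote by $b_V(x)$ the infimum of $b(C)$ over the open books tangent to $V$ at $x$.
\smallskip

The question we study is whether area alone controls curvature. Known integral estimates need a further assumption: stability \cite{SSY}, a genus bound \cite{Ilm}, or area minimality, either in codimension one \cite{CN,NV} or modulo $2$ \cite{Lihn}. Without such assumptions there are the rectifiability theorems \cite{Men,BDF}, and the recent preprints \cite{OA1,OA2} on the size of the singular set, which we do not use. These statements do not estimate $A_V$. To our knowledge, in arbitrary codimension no bound on $\int|A_V|^p\,d\mu$ in terms of area was known for any $p>0$. We obtain the optimal exponent.

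\begin{teo}\label{t:main}
Let $V$ be a stationary integral $n$-varifold in $\bB_4\subset\R^N$ with $\mu(\bB_4)\le\Lambda$. Then:
\begin{enumerate}[(i)]
\item for every $\lambda>0$,
$$\mu\big(\{x\in\bB_1:|A_V(x)|>\lambda\}\big)\le \frac{C(n,N,\Lambda)}{\lambda}\,;$$
\item at $\HH^{n-1}$-almost every point of $\mathcal S_V$ all tangent cones are open books, and, in the sense of upper integrals,
$$\int_{\mathcal S_V\cap\bB_1}b_V\,d\HH^{n-1}\le C(n,N)\,\Lambda^2;$$
\item for every $r>0$,
$$\iint_{x,y\in\bB_2,\ |x-y|<r}|S-T|^2\,dV(x,S)\,dV(y,T)\le C(n,N)\,\Lambda^2\,r^{n+1}.$$
\end{enumerate}
\end{teo}

The first clause of (ii) is already in \cite{NV}; the three estimates are new.

\begin{oss}[Stationary varifolds and the thin obstacle problem]\label{r:csv}
In the proof of (ii) we use the argument of Colombo, Spolaor and Velichkov \cite{CSV}. They compare a monotone quantity at two points of a rectifiable singular set, deduce that blow-ups split along its tangent plane, and are left with an explicit list of models. For stationary varifolds the models are the open books. For (i) and (iii) we need a quantitative comparison of two points, valid at every scale and with no singular set at hand. This is Lemma \ref{l:main}. Its kernel is found by requiring equality on the models.
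\end{oss}

\begin{oss}[Optimality]\label{r:sharp}
By (i), $\int_{\bB_1}|A_V|^p\,d\mu\le C(n,N,\Lambda,p)$ for every $p<1$. No such bound holds for $p>1$, and the powers of $\lambda$, $r$ and $\Lambda$ displayed in Theorem \ref{t:main} cannot be improved; see Appendix \ref{a}. We do not decide whether $A_V$ is bounded in $L^1$ itself.
\end{oss}

\section{Main lemma and proof of Theorem \ref{t:main} (ii) and (iii)}

In this section the constants in $\lesssim$ and $\approx$ depend only on $n$ and $N$. In double integrals, $(x,S)$ and $(y,T)$ are both integrated against $V$, and $z=x-y$. Fix a radial $\beta\in C_c^\infty(\bB_1)$ with $0\le\beta\le1$ and $\beta=1$ on $\bB_{1/2}$. For $\varrho>0$ and $0\le r\le\varrho$ we set
$$\jz=(|z|^2+r^2)^{1/2},\qquad \Phi_r(z)=\beta(z/\varrho)\jz^{1-n},\qquad
\varpi_r(\chi)=-\int(\Phi_r*\mu)\,\Delta_S\chi\,dV.$$
Thus $\varpi_r$ is minus the Laplacian, on $V$, of a potential of $\mu$. The next lemma says that it is almost positive.

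\begin{lemma}[Two-point lemma]\label{l:main}
Let $V$ be stationary, with finite mass, in $\bB_{2\varrho}(x_0)$, and let $0<r\le\varrho$. Let $\zeta\in C_c^\infty(\bB_{\varrho/4}(x_0))$ satisfy $0\le\zeta\le2$ and $|\nabla\zeta|\le a/\varrho$, with $a\ge1$. Then
\begin{multline}\label{e:main}
c\iint\zeta(x)\zeta(y)\frac{r^2|S-T|^2}{\jz^{n+3}}\le\varpi_r(\zeta^2)\\
+Ca^2\iint_{x,y\in\bB_{2\varrho}(x_0)}|S-T|^2\Big(\frac{\sqrt{\zeta(x)\zeta(y)}}{\varrho\,\jz^{n}}+\frac1{\varrho^2\jz^{n-1}}\Big),
\end{multline}
where $c>0$ and $C$ depend only on $n$ and $N$.
\end{lemma}

\begin{oss}
Neither rectifiability nor a lower density bound is used in Lemma \ref{l:main}, so Theorem \ref{t:main} (iii) holds for every stationary varifold. In codimension one, the positivity in Step 2 below is akin to Tartar's inequality for divergence-free matrix fields \cite{Tar} and to compensated integrability \cite{Ser}. In higher codimension we need all the exterior powers of $S$.
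\end{oss}

\begin{proof}[Proof of Lemma \ref{l:main}]
\emph{Step 1. A matrix attached to two planes.} Choose orthonormal bases $(v_i)$ of $S$ and $(w_i)$ of $T$ with $v_i\cdot w_j=c_i\delta_{ij}$ and $c_i\in[0,1]$. Put $s_i=1-c_i^2$. The spaces $P_i=\operatorname{span}(v_i,w_i)$ are mutually orthogonal, and
$$ST=\sum_ic_i\,v_i\otimes w_i,\qquad (S-T)^2=\sum_is_iP_i.$$
With $\tau=2/3$, define
$$h=\frac1\tau\Big(1-\prod_j(1-\tau s_j)\Big),\qquad m_i=\frac1\tau\Big(1-\prod_{j\ne i}(1-\tau s_j)\Big),$$
$$R=\sum_im_ic_i\,v_i\otimes w_i,\qquad M=(S-T)^2+R.$$
Then $h\approx|S-T|^2$ and $|R|\lesssim h$, and $h=s_i+m_i(1-\tau s_i)$ for every $i$. We claim that
\begin{equation}\label{e:alg}
\xi\cdot M\xi\le h|\xi|^2\quad\text{for every }\xi\in\R^N,\qquad\qquad \tr M\ge(n+1)h.
\end{equation}
On $P_i$, the largest eigenvalue of the symmetric part of $M$ is $s_i+m_ic_i(1+c_i)/2$. Since $c_i(1+c_i)/2\le1-\frac34s_i$, it is at most $h$. This is the first inequality. Next,
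$$\tr M=2\sum_is_i+\sum_im_i(1-s_i)=nh+\sum_is_i-(1-\tau)\sum_is_im_i.$$
Let $X$ be a sum of independent Bernoulli variables with means $\tau s_i$. Then
$$\tau^2\sum_is_im_i=\mathbb E\big[X1_{X\ge2}\big]\le2\,\mathbb E(X-1)_+=2\tau\Big(\sum_is_i-h\Big).$$
As $2(1-\tau)=\tau$, the second inequality follows.

If $S$ and $T$ contain two pages of an open book, then $M=h\,\mathrm{Id}$ on $S+T$, and \eqref{e:alg} holds with equality for $\xi\in S+T$.

\emph{Step 2. Positivity.} For $1\le q\le n$, define the matrix $L_q(S,T)$ by the Hilbert--Schmidt product
$$\xi\cdot L_q\eta=\big\langle\iota_\xi\circ\wedge^qS,\ \iota_\eta\circ\wedge^qT\big\rangle,$$
where $\iota$ is interior multiplication. Expanding in the bases $v_I$ and $w_I$ gives $L_q=\sum_i\sigma_{q-1}^{(i)}c_i\,v_i\otimes w_i$. Here $\sigma_{q-1}^{(i)}$ is the elementary symmetric polynomial of degree $q-1$ in $(c_j^2)_{j\ne i}$. Since $1-\tau s_j=(1-\tau)+\tau c_j^2$,
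$$R=\tau^{-1}ST-\sum_{q=1}^n\tau^{q-2}(1-\tau)^{n-q}L_q.$$
The function $\jz^{1-n}$ is a mixture of Gaussians, so it equals $\int e^{i\xi\cdot z}\,d\nu(\xi)$ for a positive measure $\nu$ with finite moments. Let $\mathcal K(x,y)=\zeta(x)\zeta(y)\jz^{1-n}$. Then
$$\iint L_q:\partial_x\partial_y\mathcal K=\int\Big|\int\iota_{\nabla(\zeta e^{i\xi\cdot x})}\circ\wedge^qS\,dV(x,S)\Big|^2d\nu(\xi)\ge0.$$
On the other hand $\iint ST:\partial_x\partial_y\mathcal K=0$, by stationarity in $x$. Hence $\iint R:\partial_x\partial_y\mathcal K\le0$. We expand the derivatives and use $|R|\lesssim h$ and $\zeta(y)\le\sqrt{\zeta(x)\zeta(y)}+a|z|/\varrho$. This gives
\begin{equation}\label{e:R}
-\iint\zeta(x)\zeta(y)\,R:D^2\jz^{1-n}\le \mathrm{Err},
\end{equation}
where $\mathrm{Err}$ denotes a term of the form of the last one in \eqref{e:main}.

\emph{Step 3. Conclusion.} Let $\Phi$ and $\chi$ be smooth and compactly supported, with $\spt\chi-\spt\Phi$ inside the domain of $V$. For fixed $x\in\spt\chi$ and any constant matrix $B$, stationarity gives $\int(TB):D^2\Phi(x-y)\,dV(y,T)=0$. Since $(S-T)^2=S+T-ST-TS$, testing with $(\Phi*\mu)\nabla\chi-\chi\nabla(\Phi*\mu)$ yields
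\begin{equation}\label{e:quad}
\int(\Phi*\mu)\,\Delta_S\chi\,dV=\iint\chi(x)\,(S-T)^2:D^2\Phi(z).
\end{equation}
Take $\Phi=\Phi_r$ and $\chi=\zeta^2$. By symmetry, $\zeta(x)^2$ may be replaced by $\zeta(x)\zeta(y)+\frac12(\zeta(x)-\zeta(y))^2$. Adding \eqref{e:R}, we obtain
$$-\iint\zeta(x)\zeta(y)\,M:D^2\jz^{1-n}\le\varpi_r(\zeta^2)+\mathrm{Err}.$$
Finally, by \eqref{e:alg},
$$-M:D^2\jz^{1-n}=\frac{n-1}{\jz^{n+1}}\Big(\tr M-(n+1)\frac{z\cdot Mz}{\jz^2}\Big)\ge(n^2-1)\frac{r^2h}{\jz^{n+3}}.\qedhere$$
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:main} (iii)]
By the monotonicity formula, $\mu(\bB_s(x))\lesssim\Lambda s^n$ for $x\in\bB_3$ and $s\le1$. Take $\varrho=1/2$, $x_0\in\bB_2$, and a fixed cut-off $\zeta$ equal to $1$ on $\bB_{\varrho/8}(x_0)$. Then $\varpi_r(\zeta^2)\lesssim\Lambda^2$ and $\iint\jz^{1/2-n}\lesssim\Lambda^2$. Set
$$J(s)=s^{-n-1}\iint_{|z|<s}\zeta(x)\zeta(y)|S-T|^2,\qquad J^*(r)=\sup_{r\le s\le\varrho}J(s)<\infty.$$
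A dyadic decomposition gives $\iint\zeta(x)\zeta(y)|S-T|^2\jz^{-n-1/2}\lesssim J^*(r)$. By \eqref{e:main} and the Cauchy--Schwarz inequality, $J(r)\lesssim\Lambda^2+\Lambda J^*(r)^{1/2}$. Hence $J^*(r)\lesssim\Lambda^2$. A finite covering of $\bB_2$ gives (iii) for small $r$. For the remaining $r$ it is trivial.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:main} (ii)]
Naber and Valtorta \cite{NV} proved that $\mathcal S_V$ is countably $(n-1)$-rectifiable. Up to an $\HH^{n-1}$-null set, it is therefore a countable disjoint union of compact subsets of $C^1$ submanifolds, on each of which the density $\Theta_V$ is continuous.

Let $x$ be a density point of one of these pieces and let $C$ be a tangent cone at $x$. We argue as in the splitting lemma of \cite{CSV}. Each $y$ in the tangent space of the piece is a limit of rescaled points of the piece. Upper semicontinuity gives $\Theta_C(y)\ge\Theta_C(0)$, so $C$ is also a cone with vertex $y$, and hence is invariant in the direction $y$. Thus $C$ is a cylinder over a one-dimensional cone, that is, an open book.

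Let $\Gamma\subset\bB_1$ be a finite union of pieces. For $R\ge1$, $r>0$ and $\gamma\in\Gamma$, put
$$j_{R,r}(\gamma)=(Rr)^{1-n}r^{-n-1}\iint_{x\in\bB_{Rr}(\gamma),\ |z|<r}|S-T|^2.$$
For small $r$, every ball of radius $Rr$ meets $\Gamma$ in measure $\lesssim(Rr)^{n-1}$. So (iii) gives $\int_\Gamma j_{R,r}\,d\HH^{n-1}\lesssim\Lambda^2$.

For a book $C$ whose pages have unit conormals $w_i$, let
$$b_R(C)=\sum_{i,j}\theta_i\theta_j\sin^2\!\alpha_{ij}\ \big|\{(s,t):0<s<R/2,\ t>0,\ |sw_i-tw_j|<1/2\}\big|.$$
Blowing up, we get $\liminf_{r\to0}j_{R,r}(\gamma)\gtrsim\inf_Cb_R(C)$ for almost every $\gamma$, the infimum being over the tangent cones at $\gamma$. These cones form a compact set. The functions $b_R$ are lower semicontinuous on it and increase to $b/8$ as $R\to\infty$. Hence $\inf_Cb_R(C)\to b_V(\gamma)/8$. We conclude by Fatou's lemma, first in $r$ and then in $R$, and by exhausting $\mathcal S_V\cap\bB_1$.
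\end{proof}

For (i) we also need the following consequence of Lemma \ref{l:main}.

\begin{lemma}\label{l:omega}
Let $V$ be as in Theorem \ref{t:main} and let $\varrho\le1/10$. There is a positive measure $\omega$ of total mass $\lesssim\Lambda^2$ such that
$$\varpi_0(\chi)\le a^2\,\omega\big(\spt\chi+\bB_\varrho\big)$$
whenever $\chi\in C_c^\infty(\bB_{5/4})$, $|\chi|\le1$, $|\nabla\chi|\le a/\varrho$ and $a\ge1$.
\end{lemma}

\begin{proof}
Choose $\zeta_l\ge0$, supported in balls $\bB_{\varrho/4}(x_l)$, with $|\nabla\zeta_l|\lesssim1/\varrho$ and with the balls $\bB_{2\varrho}(x_l)\subset\bB_2$ of bounded overlap. We require $\sum_l\zeta_l^2$ to be a fixed cut-off function, equal to $1$ on $\bB_{5/4}$. Let
$$E_l=\varrho^{-1}\iint_{x,y\in\bB_{2\varrho}(x_l)}|S-T|^2|z|^{-n}.$$
By (iii), $\sum_lE_l\lesssim\Lambda^2$. Letting $r\to0$ in \eqref{e:main}, we find a constant $C$ such that
$$\omega_l:=\varpi_0(\zeta_l^2)+CE_l\ge E_l,\qquad \varpi_0\big((2-\chi)\zeta_l^2\big)\ge-Ca^2E_l.$$
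Hence $\varpi_0(\chi\zeta_l^2)\lesssim a^2\omega_l$. Moreover $\sum_l\omega_l\lesssim\Lambda^2$, because $\varpi_0(\sum_l\zeta_l^2)\lesssim\Lambda^2$. A constant multiple of $\sum_l\omega_l\delta_{x_l}$ has the required properties.
\end{proof}

\section{Curvature of almost flat varifolds}

From now on, points are written as $(x,y)\in\R^n\times\R^{N-n}$. We let $\pi$ be the projection onto the first factor, $B_r(x)$ the balls of $\R^n$, and $\bC_r=\pi^{-1}(B_r)$. In this section constants may also depend on an integer $Q\ge1$.

We call $(V,u,K)$ a \emph{graphical triple} if:
\begin{itemize}
\item $V$ is a stationary integral varifold in $\bC_1$ with bounded support;
\item $u=\sum_{j=1}^Q[\![u_j]\!]$ is a $Q$-valued map on $B_1$ with Lipschitz constant at most $1$;
\item $V$ coincides with the graph of $u$ over the Borel set $K\subset B_1$.
\end{itemize}
The \emph{defect} of the triple is the measure on $B_1$ given by
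$$\fe=\pi_\#\big((|S-\pi|^2+1_{\pi^{-1}(B_1\setminus K)})\,\mu\big)+\big(|Du|^2+1_{B_1\setminus K}\big)\,dx.$$
We will often use that $\pi S\pi=\pi+O(|S-\pi|^2)$, and that for Borel functions $\psi$
\begin{equation}\label{e:graph}
\Big|\int\psi\,d\mu-\sum_j\int\psi(x,u_j(x))\,dx\Big|\lesssim\int\sup_y|\psi(x,y)|\,d\fe(x).
\end{equation}
Since $V$ is rectifiable, its stationarity may be tested with Lipschitz vector fields.

Fix a unit vector $e\in\R^{N-n}$ and write $t=e\cdot y$. Let $f_1\le\dots\le f_Q$ be the numbers $e\cdot u_j(x)$ in increasing order. These are Lipschitz functions on $B_1$. We call a $Q$-tuple of functions $(g_k)$ \emph{admissible} if $\sum_kg_k$ is harmonic and $\sum_{k>m}g_k$ is subharmonic for every $m$.

Put $p=1+1/n$ and $n^*=n/(n-1)$, so that $1<p<n^*$. Fix $c_0\le2^{-n-2}$ such that every half-space meeting $B_{0.95}$ covers more than a fraction $c_0$ of $B_1$. We say that a tuple $(g_k)$ is \emph{$(\delta,\sigma)$-close} on a ball $B$ if $\max_k|f_k-g_k|\le\delta$ on $B$, outside a set of measure $\sigma|B|$. A tuple $\bL=(L_k)$ of affine functions \emph{$\delta$-fits} $B$ if it is $(\delta,c_0)$-close on $B$ and
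$$\int_{\pi^{-1}(B)}d_\bL^{\,p}\,d\mu\le\delta^p|B|,\qquad\text{where}\quad d_\bL=\min_k|t-L_k(x)|.$$

\begin{lemma}\label{l:approx}
There are constants $\sigma\in(0,c_0)$ and $C$, and for every $\eta>0$ there is $\eps>0$, with the following property. Suppose that $\fe(B_1)\le\eps$ and that $\bL$ $\delta$-fits $B_1$, for some $\delta>0$. Then:
\begin{enumerate}[(a)]
\item every affine tuple which is $(\sigma\delta,\sigma)$-close on $B_{1/2}$ also $(\delta/4)$-fits $B_{1/2}$;
\item there is an admissible tuple $(g_k)$ on $B_{1/2}$ which is $(\eta\delta,\eta)$-close on $B_{1/2}$ and satisfies $\|g_k-L_k\|_{L^{n^*}(B_{1/2})}\le C\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. Energy estimate, and proof of (a).} By the choice of $c_0$, we have $L_{k+1}-L_k\ge-2\delta$ on $B_{0.95}$. Put $k$ and $k+1$ in the same group when $(L_{k+1}-L_k)(0)<C_1\delta$, where $C_1$ is a large constant. Choose one function $\Lambda_i$ from each group, in increasing order. Then $|L_k-\Lambda_i|\lesssim\delta$ for $k$ in group $i$. On $B_{0.9}$, the gaps $\gamma_i=\Lambda_{i+1}-\Lambda_i$ satisfy
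$$\gamma_i\approx\gamma_i(0)\ge\delta,\qquad|\nabla\gamma_i|\lesssim\gamma_i.$$

We now straighten the graphs of the $\Lambda_i$. Choose numbers $z_i$ with $z_{i+1}-z_i=\gamma_i(0)/\delta$. In the $i$-th gap write $t=\Lambda_i+s\gamma_i$ with $0\le s\le1$, and set
$$Z=z_i+s\,\gamma_i(0)/\delta,\qquad Y=e-\nabla\Lambda_i-s\nabla\gamma_i.$$
Above the highest $\Lambda_i$ and below the lowest one, set $Z=z_i+(t-\Lambda_i)/\delta$ and $Y=e-\nabla\Lambda_i$. Then $Z$ and $Y$ are Lipschitz, and $\nabla Z=aY/\delta$ with $a\approx1$. In the $i$-th gap $\dv_SY=-\gamma_i^{-1}\nabla\gamma_i\cdot SY$, so $|\dv_SY|\lesssim|SY|$ everywhere. The function $\mathsf d=\min_i|Z-z_i|$ satisfies $1+\mathsf d\approx1+d_\bL/\delta$.

Following Boccardo and Gallou\"et \cite{BG}, take a bounded function $\theta$ with $\theta'(Z)=(1+\mathsf d)^{-p}$. Test with $\varphi^2\theta(Z)Y$, where $\varphi(x)$ is a cut-off in $B_{0.9}$. This gives
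$$\int\varphi^2\frac{|S\nabla Z|^2}{(1+\mathsf d)^p}\,dV\lesssim\int\varphi\,|S\nabla Z|\,dV.$$
Since $\int_{\bC_{0.9}}(1+\mathsf d)^p\,d\mu\lesssim1$, the Cauchy--Schwarz inequality bounds both sides. Together with the Michael--Simon inequality \cite{Sim}, we get
\begin{equation}\label{e:energy}
\int_{\bC_{0.8}}\Big(\frac{|S\nabla Z|^2}{(1+\mathsf d)^p}+|S\nabla Z|+\mathsf d^{\,n^*}\Big)\,dV\lesssim1.
\end{equation}

Let $\bL'$ be as in (a). It is within $C\delta$ of $\bL$ on half of $B_{1/2}$, and hence on $B_1$. So $d_{\bL'}/\delta$ is bounded in $L^{n^*}(\mu)$ on $\bC_{1/2}$. Also $d_{\bL'}\le\sigma\delta$ there, outside a set of $\mu$-measure $\lesssim\sigma+\eps$. As $p<n^*$, H\"older's inequality proves (a) for small $\sigma$ and $\eps\le\sigma$.

\emph{Step 2. Compactness.} For (b), consider any sequence of data with $\fe(B_1)\to0$. We omit its index and pass to subsequences freely. It suffices to prove that (b) holds eventually, for any given $\eta$ and with $C$ independent of the sequence. We may assume that the groups do not change.

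Fix $i$ and let $w_k=Z(x,f_k(x))-z_i$ for all $k$. Let $\psi$ be a smooth step function and $F=\sum_k\psi(w_k)$. Testing with $\psi(Z-z_i)X(x)$, for horizontal $X$, and using \eqref{e:graph}, we find on $B_{0.8}$
$$\nabla F=\nu+\dv\nu',\qquad|\nu|\le\pi_\#\big(|\psi'(Z-z_i)|\,|S\nabla Z|\,V\big),\qquad|\nu'|\lesssim\fe.$$
As in Allard's strong constancy lemma \cite{All86}, it follows that $F$ is precompact in $L^1_{\rm loc}$. Indeed, after localization, $F$ is the sum of first-order potentials of bounded measures, which are precompact, and of singular integrals of $\nu'$, which tend to $0$ in measure. Using countably many $\psi$, we find that $w_k\to\bar w_k\in[-\infty,\infty]$ almost everywhere.

Let $\kappa$ be a weak limit of the images of $|S\nabla Z|\,V$ on $\bC_{0.8}$ under $Z-z_i$. Its mass is $\lesssim1$ by \eqref{e:energy}. The total variation of $\sum_k\psi(\bar w_k)$ is at most $\int|\psi'|\,d\kappa$. Thus, for almost every $s$, the total variation of $\#\{k:\bar w_k>s\}$ is at most the Lebesgue density of $\kappa$ at $s$. The sets $\{\bar w_k>s\}$ are superlevel sets of this integer-valued function, so their perimeters obey the same bound. By the coarea formula, all truncations of $\bar w_k$ have total variation $\lesssim1$.

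If $k$ is in group $i$, then $|\bar w_k|\lesssim1$ on half of $B_{0.8}$. The Sobolev--Poincar\'e inequality therefore gives $\|\bar w_k\|_{L^{n^*}(B_{0.8})}\lesssim1$. Inverting $Z$, we conclude that $(f_k-L_k)/\delta$ converges almost everywhere in $B_{0.8}$, to a function whose $L^{n^*}$ norm is $\lesssim1$.

\emph{Step 3. The limit inequality.} Call a gap \emph{wide} if $\gamma_i(0)/\delta\to\infty$. We may assume that the other ratios converge. The wide gaps divide the indices into \emph{blocks}. In each block $\alpha$ choose one of the $\Lambda_i$, call it $\Lambda^\alpha$, and set $v_\alpha=(t-\Lambda^\alpha)/\delta$. By Step 2,
$$(f_k-\Lambda^\alpha)/\delta\to\bar g_k\quad\text{almost everywhere, for }k\in\alpha.$$
It remains to show that $(\bar g_k)$ is admissible, since then $g_k=\Lambda^\alpha+\delta\bar g_k$ satisfies (b). In the rest of the proof, constants may depend on the sequence.

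Let $(\vartheta_\alpha)$ be a partition of unity made of functions of $Z$, which passes smoothly from one block to the next in the middle third $\frac13\le s\le\frac23$ of each wide gap. Let $\mathcal M$ be the union of these middle thirds. On $\mathcal M$ we have $\mathsf d\to\infty$. Hence \eqref{e:energy} gives $\int_{\mathcal M\cap\bC_{0.8}}|S\nabla Z|\,dV\to0$.

Fix a block $\alpha$ and an affine function $l(x)$. Fix also a smooth convex $P$ such that $P(s)=s_+$ for large $|s|$. Define
\begin{align*}
\Psi&=\vartheta_\alpha P(v_\alpha-l)+\sum_{\alpha'>\alpha}\vartheta_{\alpha'}v_{\alpha'},\\
\Xi&=\vartheta_\alpha P'(v_\alpha-l)\nabla(v_\alpha-l)+\sum_{\alpha'>\alpha}\vartheta_{\alpha'}\nabla v_{\alpha'}.
\end{align*}
Outside $\mathcal M$ we have $\Xi=\nabla\Psi$ and $\dv_S\Xi\ge0$. In the middle third of a wide gap $\gamma$, the two adjacent partition functions satisfy $|S\nabla\vartheta|\lesssim\delta|S\nabla Z|/\gamma$. The two adjacent functions $v_{\alpha'}$, and the difference of their gradients, are $O(\gamma/\delta)$ there. So on $\mathcal M$
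$$|S(\Xi-\nabla\Psi)|+|\dv_S\Xi|\lesssim|S\nabla Z|.$$
Testing with $\varphi\,\Xi-\Psi\nabla\varphi$, where $0\le\varphi\in C_c^\infty(B_{0.8})$, we get
$$\liminf\int\Psi\,\Delta_S\varphi\,dV\ge0.$$
Since $|\Psi|\lesssim1+\mathsf d$, the integrands are equi-integrable by \eqref{e:energy}, and we can pass to the limit. Letting also $P\to s_+$, we find that
\begin{equation}\label{e:sub}
\sum_{k\in\alpha}(\bar g_k-l)_++\bar g^{\,\rm up}\quad\text{is subharmonic for every affine }l,
\end{equation}
where $\bar g^{\,\rm up}$ is the sum of the $\bar g_k$ over the blocks above $\alpha$.

\emph{Step 4. Partial sums.} We use a real version of Kiselman's minimum principle \cite{Kis}. For an integer $1\le m\le\#\alpha$, let
$$G(x,s)=\sum_{k\in\alpha}(\bar g_k(x)-s)_++ms+\bar g^{\,\rm up}(x).$$
Then $\min_sG(x,s)$ is $\bar g^{\,\rm up}$ plus the sum of the last $m$ functions $\bar g_k$ of the block.

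Mollify $G$ in $(x,s)$ and add $\epsilon s^2$. The resulting function $\tilde G$ is smooth and strictly convex in $s$. By \eqref{e:sub}, $\tilde G(x,l(x))$ is subharmonic for every affine $l$. Let $s(x)$ be the minimizer of $\tilde G(x,\cdot)$, and let $l$ be its first-order Taylor polynomial at a point $x_0$. Then $\tilde G(x,l(x))-\min_s\tilde G(x,s)=O(|x-x_0|^4)$. Hence $\min_s\tilde G$ is subharmonic. It converges to $\min_sG$ in $L^1_{\rm loc}$ as we remove first the mollification and then $\epsilon$.

So all the sums $\sum_{k>m}\bar g_k$, $0\le m<Q$, are subharmonic. Replacing $e$ by $-e$ shows that the total sum is harmonic.
\end{proof}

The next proposition bounds the curvature by the Laplacian of the \emph{thickness}
$$W(x)=\sum_{i,j}|u_i(x)-u_j(x)|.$$

\begin{prop}\label{p:flat}
There are constants $C$ and $\fm_0>0$ with the following property. Let $(V,u,K)$ be a graphical triple with $\spt\mu\subset\{|y|<1\}$, and let $0<\fm\le\fm_0$. Suppose that $\fe(B_1)\le\fm$ and that
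\begin{equation}\label{e:thick}
\int W\Delta\zeta\,dx\le a^2\fm
\end{equation}
whenever $\zeta\in C_c^\infty(B_{2/3})$, $0\le\zeta\le1$, $|\nabla\zeta|+|D^2\zeta|^{1/2}\le a$ and $a\ge1$. Then
$$\mu\big(\bC_{1/2}\cap\{|A_V|>C\}\big)\le C\fm.$$
\end{prop}

\begin{proof}
The proof is a Calder\'on--Zygmund argument, with a stopping time regularized as in \cite{DS}. Reducing to an elliptic equation on a Whitney decomposition is also the approach of \cite{Men}. Fix $e$. We will choose a small $\eta$, then $\eps$ from Lemma \ref{l:approx}, and then $\fm_0$. Implicit constants do not depend on $e$, $\eta$ or $\eps$.

\emph{Step 1. Stopping time.} Let $\ell_0\approx\fm^{1/(4n+8)}$ be a power of $2$. Call $B_\ell(x)$ \emph{flat} if $\fe(B_\ell(x))\le\eps\ell^n$ and some affine tuple is $(\sigma\ell^2,\sigma)$-close on it. For $x\in B_{3/4}$ and dyadic $\ell\le\ell_0$, call $B_\ell(x)$ \emph{good} if $B_{\ell'}(x)$ is flat for all dyadic $\ell'\in[\ell,\ell_0]$.

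Let $\bar f_k$ be the mean of $f_k$ on $B_1$, so that $\int|f_k-\bar f_k|^2\lesssim\fm$. If $\fm_0$ is small, the constant tuple $(\bar f_k)$ shows that all balls with $\ell_0/64\le\ell\le\ell_0$ are good. It also $\ell_0^2$-fits $B_{\ell_0}(x)$. By induction and Lemma \ref{l:approx} (a), rescaled, every good ball of radius $\ell$ is $\ell^2$-fitted by some affine tuple. So Lemma \ref{l:approx} (b) applies on every good ball. Set
$$s(x)=\inf\{\ell:B_\ell(x)\text{ is good}\},\qquad r(x)=\inf_{x'\in B_{3/4}}\big(s(x')+|x-x'|\big),$$
and $\Omega=\{r>0\}$. The function $r$ is $1$-Lipschitz and $r\le s\le\ell_0/64$. From here on we work in $B_{2/3}$.

\emph{Step 2. Gluing.} Suppose $\ell>0$ and $r(x)\le\ell\le\ell_0/64$. Then $B_{2\ell}(x)$ lies in the concentric half of a good ball of radius less than $16\ell$. Lemma \ref{l:approx} (b) gives an affine tuple $L^{x,\ell}$ and an admissible tuple $g^{x,\ell}$ on $B_{2\ell}(x)$, such that
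\begin{equation}\label{e:local}
\ell^{-n/n^*}\|g^{x,\ell}-L^{x,\ell}\|_{L^{n^*}}\lesssim\ell^2,\qquad g^{x,\ell}\text{ is }(C\eta\ell^2,C\eta)\text{-close}.
\end{equation}
In particular, the affine tuples of neighboring balls of comparable radii differ by $O(\ell^2)$. Also, by admissibility, $|\Delta g^{x,\ell}|(B_\ell(x))\lesssim\ell^n$.

Cover $\Omega$ by Whitney balls $B_q$, with centers $x_q$ and radii $r_q=r(x_q)/100$. Let $(\psi_q)$ be an associated partition of unity, supported in the balls $2B_q$. Write $L^q$ and $g^q$ for the tuples attached to $(x_q,r(x_q))$. Define
$$F=\sum_q\psi_qL^q,\qquad\tilde f=\sum_q\psi_qg^q\quad\text{on }\Omega,\qquad\qquad F=\tilde f=f\quad\text{outside }\Omega.$$
By the compatibility of the $L^{x,\ell}$, Whitney's construction \cite[Chapter VI]{Ste} shows that $F\in C^{1,1}$, with $|D^2F|\lesssim1$. We have $\tilde f-F=\sum_q\psi_q(g^q-F)$, and the Laplacian of the $q$-th term is a measure on $2B_q$ of mass $\lesssim r_q^n$. Thus $\Delta\tilde f$ is a measure, equal to $\Delta F\,dx$ outside $\Omega$.

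By Menne's theorem, at almost every point of $K$ the function $f_k$ agrees, on a set of density one, with $e\cdot\gamma$. Here $\gamma$ is a $C^2$ map whose graph is a sheet of $V$ and satisfies the minimal surface system at that point. Hence, almost everywhere outside $\Omega$,
\begin{equation}\label{e:good}
|\Delta F|\lesssim|Du|^2+1_{B_1\setminus K}.
\end{equation}
Moreover $|e\cdot D^2\gamma|\lesssim1$ for every such sheet, almost everywhere in $K\setminus\Omega$.

If $2B_q$ meets $2B_{q'}$, then \eqref{e:local} and H\"older's inequality give $\|g^q-g^{q'}\|_{L^1(4B_q)}\lesssim\eta^{1/n}r_q^{n+2}$. Interpolating with the bound on the Laplacians,
$$\|\nabla(g^q-g^{q'})\|_{L^1(2B_q)}\lesssim\eta^{1/(2n)}r_q^{n+1}.$$
So on $\Omega$ the measure $\Delta\tilde f$ equals $\sum_q\psi_q\Delta g^q$, up to an error of mass $\lesssim\eta^{1/(2n)}r_q^n$ in each $2B_q$. Together with \eqref{e:good}, this gives, for $0\le m<Q$ and $R\le0.6$,
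\begin{equation}\label{e:pos}
\Delta\sum_{k>m}\tilde f_k=\nu_m+\nu_m',\qquad|\nu_m'|(B_R)\lesssim\fm+\eta^{1/(2n)}|\Omega\cap B_{R+\ell_0}|,
\end{equation}
where $\nu_m\ge0$ and $\nu_0=0$. Finally, $f$ is Lipschitz and is close to $L^q$ on most of $2B_q$. Therefore $|f-L^q|\lesssim r_q$ on $2B_q$, and
\begin{equation}\label{e:L1}
\|\tilde f-f\|_{L^1(B_R)}\lesssim\ell_0\,|\Omega\cap B_{R+\ell_0}|.
\end{equation}

\emph{Step 3. The size of $\Omega$.} For a function $w$, let
$$w^\sharp(x)=\sup_{\ell\le\ell_0}\ \inf_{L\text{ affine}}\ \ell^{-n-2}\int_{B_\ell(x)}|w-L|.$$
Let $x\in\Omega$ and $s=s(x)$. Then $B_{s/2}(x)$ is not flat. On this ball $r\le2s$, so by \eqref{e:local} the tuple $\tilde f$ is $(C\eta s^2,C\eta)$-close on it. If $\eta$ is small, Chebyshev's inequality leaves two possibilities. Either $\fe(B_{s/2}(x))>\eps(s/2)^n$, or $\tilde f_k^\sharp(x)\ge c\sigma^2$ for some $k$. By the maximal inequality, the points of the first kind have measure $\lesssim\fm/\eps$.

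If $w$ is the Newtonian potential of a measure $\nu$, then $w^\sharp$ is bounded by a constant times the sum of two terms: the maximal function of $\nu$, and the maximal truncated singular integral associated with the Hessian of the Newtonian kernel. Hence $|\{w^\sharp>\lambda\}|\lesssim\|\nu\|/\lambda$; see \cite{CZ,Ste}.

Let $R_i=0.6-2^{-i}/10$ and $d_i=R_{i+1}-R_i$. Choose a cut-off $\zeta_i$, equal to $1$ on $B_{R_i+d_i/2}$ and supported in $B_{R_i+3d_i/4}$, with $|D^j\zeta_i|\lesssim d_i^{-j}$. The function $\zeta_i(\tilde f_k-\bar f_k)$ is the potential of $\zeta_i\Delta\tilde f_k$, plus a function which is harmonic in $B_{R_i+d_i/2}$. On $B_{R_i+d_i/4}$, the Hessian of the latter is
$$\lesssim d_i^{-n-2}\|\tilde f_k-\bar f_k\|_{L^1(B_{0.6})}\lesssim d_i^{-n-2}\ell_0.$$
Suppose that $\ell_0\le c_1d_i^{n+2}$, with $c_1$ small. Writing $X_i=|\Omega\cap B_{R_i}|$, we then obtain
$$X_i\lesssim\frac\fm\eps+\sum_k\int\zeta_i\,d|\Delta\tilde f_k|.$$
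Now set
$$W^e=\sum_{j<k}(f_k-f_j)=2\sum_{m=1}^{Q-1}\sum_{k>m}f_k-(Q-1)\sum_kf_k.$$
By \eqref{e:pos} and \eqref{e:L1},
$$X_i\le C_2\int W^e\Delta\zeta_i\,dx+\frac{C\fm}\eps+C\big(\eta^{1/(2n)}+c_1\big)X_{i+1},$$
where $C_2>0$ does not depend on $e$ or $i$.

Choose $\eta$ and $c_1$ so that the coefficient of $X_{i+1}$ is at most $\theta=2^{-(n+2)(4n+8)}$. This also fixes $\eps$, and from now on constants may depend on these choices. Let $i_0$ be the first index with $\ell_0>c_1d_{i_0}^{n+2}$. Then $\theta^{i_0}\lesssim\ell_0^{4n+8}\lesssim\fm$. Iterating,
\begin{equation}\label{e:iter}
|\Omega\cap B_{1/2}|\le C_2\sum_{i<i_0}\theta^i\int W^e\Delta\zeta_i\,dx+C\fm.
\end{equation}

\emph{Step 4. Averaging in $e$.} By Step 2, the right-hand side of \eqref{e:iter} bounds the measure of the set of $x\in K\cap B_{1/2}$ at which some sheet has $|e\cdot D^2\gamma|>C$. The average of $W^e$ over the unit sphere is a positive multiple of $W$. So, by \eqref{e:thick}, the average of the right-hand side of \eqref{e:iter} is $\lesssim\sum_i\theta^id_i^{-2}\fm\lesssim\fm$.

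A sheet with $|D^2\gamma|>C'$, for $C'$ large, has $|e\cdot D^2\gamma|>C$ for a fixed fraction of the directions $e$. Since $|A_V|\lesssim|D^2\gamma|$ over $K$, and $\mu(\pi^{-1}(B_1\setminus K))\le\fm$, Fubini's theorem concludes the proof.
\end{proof}

\section{Proof of Theorem \ref{t:main} (i)}

We need Almgren's Lipschitz approximation. The following form is the flat case of the approximation theorem in \cite[Section 2]{BDF}; see also \cite{BDD}.

\begin{teo}[Lipschitz approximation]\label{t:lip}
Let $V$ be a stationary integral varifold in $\bC_5$ with $\spt\mu\subset\{|y|<1\}$. Suppose that $|\mu(\bC_R)/|B_R|-Q|<1/2$ for $R=3$ and $R=5$. If $E=\int_{\bC_5}|S-\pi|^2\,dV$ is smaller than a constant depending on $n$, $N$ and $Q$, then there are $u$ and $K$ such that $(V,u,K)$ is a graphical triple with $\fe(B_1)\le C(n,N,Q)\,E$.
\end{teo}

\begin{proof}[\bf Proof of Theorem \ref{t:main} (i)]
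Constants now depend on $n$, $N$ and $\Lambda$. Let $\rho>0$ be small, and let $\omega$ be given by Lemma \ref{l:omega} with $\varrho=\varrho_0\rho$. The constant $\varrho_0\le1/10$ is fixed in Step 1. For $x_0\in\spt\mu\cap\bB_1$, set
$$\fm(x_0)=\rho+\rho^{1-n}\omega(\bB_{10\rho}(x_0))+\rho^{-2n}\iint_{\bB_{10\rho}(x_0)\times\bB_{10\rho}(x_0)}|S-T|^2.$$
By Lemma \ref{l:omega} and (iii), the sum of $\fm(x_0)$ over a maximal $\rho/4$-separated subset of $\spt\mu\cap\bB_1$ is $\lesssim\rho^{1-n}$. We will show that
\begin{equation}\label{e:goal}
\mu\big(\bB_{\rho/4}(x_0)\cap\{|A_V|>C/\rho\}\big)\lesssim\rho^n\,\fm(x_0).
\end{equation}
Summing over $x_0$ then gives (i) for large $\lambda=C/\rho$. For the remaining $\lambda$, (i) follows from the mass bound.

Translate and rescale so that $x_0=0$ and $\rho=1$, and write $\fm=\fm(x_0)$. We may assume that $\fm$ is small, since otherwise \eqref{e:goal} follows from the monotonicity formula.

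\emph{Step 1. Isolating a group of sheets.} Since $\mu(\bB_{10})\gtrsim1$, after a rotation we have $\int_{\bB_{10}}|S-\pi|^2\,dV\lesssim\fm$. We use Allard's compactness theorem, the constancy theorem and the monotonicity formula. They show that, for small $\fm$, the varifold $V$ is as close as we wish in $\bB_8$ to a sum of boundedly many planes parallel to $\pi$. This holds both in measure and in Hausdorff distance.

Hence there are a constant $\varrho_0=\varrho_0(n,N,\Lambda)$ and a number $R\in[0.6,0.8]$ such that $\spt\mu$ does not meet $B_6\times\{||y|-R|<\varrho_0\}$. The restriction $V'$ of $V$ to $B_5\times\{|y|<R\}$ is stationary in $\bC_5$. It satisfies the assumptions of Theorem \ref{t:lip} for some $1\le Q\lesssim1$. We get a graphical triple $(V',u,K)$ with $\fe(B_1)\lesssim\fm$. Let $\mu'$ be the weight of $V'$.

By Proposition \ref{p:flat}, it remains to prove \eqref{e:thick} with $C\fm$ in place of $\fm$. Let $\zeta$ and $a$ be as in \eqref{e:thick}. Apply Lemma \ref{l:omega} to the product of $\zeta$ and a vertical cut-off whose transition lies in the empty region. The kernel $\Phi_0$ has range $\varrho_0$, so it does not see the rest of $V$. Thus
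\begin{equation}\label{e:varpi}
-\int(\Phi_0*\mu')\,\Delta_S\zeta\,dV'\lesssim a^2\fm.
\end{equation}

\emph{Step 2. From the potential to the thickness.} By scaling, there is $c_2>0$ such that
$$\int_{\R^n}\big((|x|^2+|y|^2)^{(1-n)/2}-|x|^{1-n}\big)\,dx=-c_2|y|.$$
It follows that $\kappa(y)=c_2|y|+\int\Phi_0(x,y)\,dx$ is smooth. Take a radial $\beta_0\in C_c^\infty(B_{1/10})$ with integral $1$, and put $\Phi=\Phi_0-\beta_0(x)\kappa(y)$. Only bounded values of $y$ will occur. By \eqref{e:quad}, applied to $V'$, the smooth correction changes the left-hand side of \eqref{e:varpi} by $O(\fm)$. So \eqref{e:varpi} also holds for $\Phi$, and now $\int\Phi(x,y)\,dx=-c_2|y|$.

We claim that, for $x\in B_{2/3}$ and bounded $y$,
\begin{equation}\label{e:pot}
\Big|(\Phi*\mu')(x,y)+c_2\sum_j|u_j(x)-y|\Big|\lesssim\int|x-x'|^{1-n}\,d\fe(x').
\end{equation}
Translate $(x,y)$ to the origin, and assume that the right-hand side is finite. Set $c_n=1/|\mathbb S^{n-1}|$ and
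\begin{gather*}
J(s,y)=\int_{|x|>s}\Phi(x,y)\,dx,\qquad G(x,y)=-c_nJ(|x|,y)\frac{x}{|x|^n},\\
X(x,y)=c_n\int_{|x|}^\infty\nabla_yJ(s,y)\,s^{1-n}\,ds.
\end{gather*}
Since $\Phi$ is radial in $x$, we have $\dv_xG=\Phi$ for $x\ne0$. Moreover $\partial_{x_i}X_\alpha=\partial_{y_\alpha}G_i$. From the formula for $\Phi_0$ we get $|\nabla_yJ|\lesssim1$ and $|D_y^2J|\lesssim(s+|y|)^{-1}$. Hence $|DX|\lesssim|x|^{1-n}$.

Apply the divergence theorem to $\sum_jG(x,u_j(x))$ outside a shrinking ball around $0$. Since $J(0,y)=-c_2|y|$, this gives
$$\sum_j\int\Phi(x,u_j)\,dx+c_2\sum_j|u_j(0)|=-\sum_j\int D_xX(x,u_j):Du_j\,dx.$$
By \eqref{e:graph}, the first term equals $\Phi*\mu'(0)$, up to $O(\int|x|^{1-n}d\fe)$. Up to an error of the same size, the right-hand side equals $-\int\dv_SX\,dV'$, where $X$ is regarded as a vertical vector field. The last integral vanishes by stationarity. To justify this, replace the lower limit $|x|$ in the definition of $X$ by $\max(|x|,\epsilon)$, and let $\epsilon\to0$. This proves \eqref{e:pot}.

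The function $\Phi*\mu'$ is bounded, by the monotonicity formula. So \eqref{e:graph} and \eqref{e:pot} give
\begin{align*}
-\int(\Phi*\mu')\,\Delta_S\zeta\,dV'&=-\sum_i\int(\Phi*\mu')(x,u_i(x))\,\Delta\zeta\,dx+O(a^2\fm)\\
&=c_2\int W\Delta\zeta\,dx+O(a^2\fm).
\end{align*}
With \eqref{e:varpi}, this is \eqref{e:thick}. Proposition \ref{p:flat} now gives \eqref{e:goal}, and the proof is complete.
\end{proof}

\appendix

\section{About Remark \ref{r:sharp}}\label{a}

Let $\Sigma\subset\R^3$ be Scherk's singly periodic minimal surface, and consider $\eps\Sigma\times\R^{n-2}\subset\R^{n+1}\subset\R^N$. As $\eps\to0$, these smooth embedded submanifolds converge to two planes, so their areas in $\bB_4$ are bounded. On the other hand, $|A|\ge c/\eps$ on a subset of $\bB_1$ of area at least $c\eps$. Therefore the right-hand side of Theorem \ref{t:main} (i) cannot be replaced by $o(1/\lambda)$, and $\int_{\bB_1}|A|^p$ is unbounded for every $p>1$.

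Next, take two mutually orthogonal families of $m$ equally spaced parallel hyperplanes of $\R^{n+1}$, all meeting $\bB_{1/2}$. The mass is comparable to $m$, and there are $m^2$ edges. The left-hand side of (ii) is comparable to $m^2$. For $r\ll1/m$, the left-hand side of (iii) is comparable to $m^2r^{n+1}$. So both estimates are sharp up to the constant.

Finally, Theorem \ref{t:main} (i) can be applied to the cone over a closed minimal submanifold $M$ of the unit sphere. It shows that $\sup_{\lambda>0}\lambda\,{\rm Vol}(\{|A_M|>\lambda\})$ is bounded in terms of the dimension, the codimension and the volume of $M$ alone.

\begin{thebibliography}{99}

\bibitem{All72} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).

\bibitem{All86} W. K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. 44 (1986).

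\bibitem{BG} L. Boccardo, T. Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. 87 (1989).

\bibitem{BDD} C. Brena, S. Decio, C. De Lellis, \emph{Remarks and conjectures on stationary varifolds}, arXiv:2503.00651.

\bibitem{BDF} C. Brena, C. De Lellis, F. Franceschini, \emph{$C^\infty$ rectifiability of stationary varifolds}, arXiv:2503.00649.

\bibitem{CZ} A. P. Calder\'on, A. Zygmund, \emph{Local properties of solutions of elliptic partial differential equations}, Studia Math. 20 (1961).

\bibitem{CN} J. Cheeger, A. Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. 66 (2013).

\bibitem{CSV} M. Colombo, L. Spolaor, B. Velichkov, \emph{Almost everywhere uniqueness of blow-up limits for the lower dimensional obstacle problem}, arXiv preprint (2019).

\bibitem{DS} G. David, S. Semmes, \emph{Singular integrals and rectifiable sets in $\R^n$}, Ast\'erisque 193 (1991).

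\bibitem{Ilm} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, preprint (1995).

\bibitem{Kis} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978).

\bibitem{Lihn} Z. Lihn, \emph{$L^2$ curvature bounds for area-minimizing currents mod(2)}, arXiv:2609.26592.

\bibitem{Men} U. Menne, \emph{Second order rectifiability of integral varifolds of locally bounded first variation}, J. Geom. Anal. 23 (2013).

\bibitem{NV} A. Naber, D. Valtorta, \emph{The singular structure and regularity of stationary varifolds}, J. Eur. Math. Soc. 22 (2020).

\bibitem{OA1} OpenAI, \emph{Almost-everywhere regularity of stationary integral varifolds}, preprint (2026), github.com/openai/math.

\bibitem{OA2} OpenAI, \emph{A codimension-one bound for the singular set of a stationary integral varifold}, preprint (2026), github.com/openai/math.

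\bibitem{SSY} R. Schoen, L. Simon, S.-T. Yau, \emph{Curvature estimates for minimal hypersurfaces}, Acta Math. 134 (1975).

\bibitem{Ser} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

\bibitem{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, Canberra, 1983.

\bibitem{Ste} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem{Tar} L. Tartar, \emph{Estimations fines des coefficients homog\'en\'eis\'es}, Ennio De Giorgi colloquium, Res. Notes in Math. 125, Pitman, 1985.

\end{thebibliography}

\end{document}
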